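\documentclass[a4paper,12pt,leqno]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\so}{\mathfrak{so}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}

\title{Orientability of closed manifolds is inaudible}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the Laplace spectrum of a closed Riemannian manifold does not determine whether it is orientable. In every dimension $n\ge4$ we construct two isospectral, locally isometric, locally homogeneous closed manifolds, exactly one of which is orientable. This answers a question of B\'erard and Webb. The basic examples are the mapping tori of a hyperbolic automorphism of the $3$-torus and of its negative. In higher dimensions, the spectra on forms can also be made to agree in all degrees up to any given bound. In the opposite direction, we use a Galois conjugation to prove that orientability is audible among closed hyperbolic manifolds of any dimension.
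\end{abstract}

MSC~2020: 58J53, 58J50

\tableofcontents

\section{Introduction}

Let $M$ be a closed Riemannian manifold; all our manifolds are connected. Its \emph{$p$-spectrum} is the list of eigenvalues, with multiplicities, of the Laplacian $\Delta=dd^*+d^*d$ on $p$-forms. Two manifolds are \emph{$p$-isospectral} if their $p$-spectra agree, and we omit $p$ when $p=0$. Following Kac \cite{K}, one calls a property \emph{audible} if the spectrum determines it. A closed $n$-manifold is orientable exactly when $0$ belongs to its $n$-spectrum. Our subject is whether functions alone suffice to detect this.

B\'erard and Webb \cite{BW95,BW} constructed two flat surfaces with boundary, only one of them orientable, with the same Neumann spectrum. The boundary condition matters: for a symmetric version of their pair, they proved that the Dirichlet spectra differ. For closed manifolds, the known results on functions go the other way. Orientability is audible among flat manifolds, by Miatello and Rossetti \cite{MR03}, and among hyperbolic surfaces, by Doyle and Rossetti \cite{DR}. An orientable and a nonorientable flat manifold can be $p$-isospectral for certain $p>0$ \cite{MR01}, but they are then not isospectral. The general question for closed manifolds is recorded as open in \cite{MR03}, and it is the first of the two problems with which \cite{BW} ends.

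Here we answer it: in each dimension $n\ge4$, a closed orientable manifold can be isospectral to a closed nonorientable one. As far as we know, there were no previous examples in any dimension. It follows that the existence of a complex structure on a closed manifold is inaudible. It also follows that, for manifolds with boundary, the Dirichlet and Neumann spectra together do not determine orientability. We do not settle the closed case in dimensions $2$ and $3$.

Section~\ref{Tori} gives a criterion for two mapping tori to be isospectral, and section~\ref{Construction} applies it to prove the main result, Theorem~\ref{Main}. In section~\ref{Eigen} we write down the eigenfunctions of the four-dimensional pair, which gives a second proof of isospectrality. Section~\ref{Forms} changes the fiber so as to obtain examples that are $p$-isospectral for all $p$ up to about one third of the dimension. In section~\ref{Galois} we show that no closed examples of constant curvature exist, the new case being that of hyperbolic manifolds of dimension at least $3$. Section~\ref{Concluding} collects some comments and open problems.

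Sections~\ref{Tori}--\ref{Forms} need little more than Fourier series. Section~\ref{Galois} is independent of them and relies on several published theorems, which are stated there.

\section{Isospectral mapping tori}\label{Tori}

Closed manifolds obtained from Sunada's theorem \cite{Su} are $p$-isospectral for every $p$, so they cannot differ in orientability. We use torus bundles instead. The idea of intertwining two Laplacians by different maps on different Fourier modes along the fibers comes from the work of Gordon \cite{Go} and Schueth \cite{Sch} on principal torus bundles. Our bundles are not principal, and their monodromy has infinite order. For three-dimensional bundles of this kind, Bolsinov, Dullin and Veselov \cite{BDV} described the spectrum by means of the orbits of the monodromy on the dual lattice. The observation we add is that these orbits do not register the sign of the monodromy, whereas orientability does when the fiber has odd dimension.

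Let $T=\R^m/\Z^m$, and suppose given:
\begin{enumerate}
\item[(a)] a matrix $A\in GL_m(\Z)$, none of whose eigenvalues is a root of unity;
\item[(b)] a smooth family $(g_s)_{s\in\R}$ of inner products on $\R^m$, viewed as flat metrics on $T$, such that $g_{s+1}(Av,Aw)=g_s(v,w)$;
\item[(c)] a finite group $E$ of affine maps $y\mapsto Dy+b$ of $T$ that acts freely, preserves every $g_s$, and commutes elementwise with $y\mapsto Ay$ and with $y\mapsto-y$.
\end{enumerate}
The group $E$ will be trivial in sections~\ref{Construction} and~\ref{Eigen}.

Give $X=\R\times T$ the metric $ds^2+g_s$, and let $E$ act on the second factor. The maps
\[
\iota(s,y)=(s,-y),\qquad \alpha_\pm(s,y)=(s+1,\pm Ay)
\]
are isometries of $X$. They commute with one another and with $E$, and $\alpha_-=\iota\alpha_+$. Each of the groups $G_\pm=\langle\alpha_\pm\rangle\times E$ acts freely, properly discontinuously and cocompactly. Thus
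\[
M_+=G_+\backslash X,\qquad M_-=G_-\backslash X
\]
are closed Riemannian manifolds of dimension $m+1$. They are the mapping tori of $A$ and $-A$ acting on $E\backslash T$. Since $\alpha_+^2=\alpha_-^2$, they have a common Riemannian double cover.

Let $\mathcal I^d$ be the space of $E$-invariant $d$-forms on $T$ with constant coefficients, and put $\mathcal I^{-1}=0$.

\begin{theorem}\label{Criterion}
The manifolds $M_+$ and $M_-$ are isospectral. More generally, let $p\ge0$, and let $d$ be whichever of $p-1$ and $p$ is odd. If $\mathcal I^d=0$, then $M_+$ and $M_-$ are $p$-isospectral.
\end{theorem}

\begin{proof}
The first assertion is the case $p=0$ of the second. We identify the smooth complex-valued forms on $M_\pm$ with the $G_\pm$-invariant ones on $X$.

For $a\in T$, let $\tau_a(s,y)=(s,y+a)$. For $\xi\in\Z^m$ and a smooth $p$-form $\omega$ on $X$, put
\[
P_\xi\omega=\int_T e^{-2\pi i\xi\cdot a}\,\tau_a^*\omega\,da .
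\]
This is the term of frequency $\xi$ in the Fourier expansion of the coefficients of $\omega$ with respect to $y$. Each $\tau_a$ is an isometry, so $P_\xi$ commutes with $\Delta$. On compact subsets of $X$, the forms $P_\xi\omega$ and all their derivatives decay faster than any power of $|\xi|$. Hence every subseries of $\omega=\sum_\xi P_\xi\omega$ converges in $C^\infty$ on compact sets. If $\phi(s,y)=(s+c,By+b)$ with $B\in GL_m(\Z)$, then pulling back by $\phi$ changes the frequency $\xi$ to $B^t\xi$; that is,
\begin{equation}\label{Freq}
\phi^*P_\xi=P_{B^t\xi}\,\phi^* .
\end{equation}

Let $L$ be the finite group of all matrices $\pm D^t$, where $D$ is the linear part of an element of $E$. The matrix $A^t$ commutes with the elements of $L$, so it permutes the $L$-orbits in $\Z^m\setminus\{0\}$. This permutation has no finite cycle. Indeed, if $(A^t)^j\xi\in L\xi$ with $j\ne0$, then $(A^t)^{j|L|}\xi=\xi$, and (a) forces $\xi=0$. Choose one $L$-orbit from each cycle, and let $S$ be the union of the chosen orbits. Then
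\begin{equation}\label{Partition}
\Z^m\setminus\{0\}=\bigsqcup_{j\in\Z}(A^t)^jS,\qquad LS=S .
\end{equation}
Set
\[
Z_0=\{0\},\qquad Z_1=\bigcup_{j\text{ even}}(A^t)^jS,\qquad Z_2=\bigcup_{j\text{ odd}}(A^t)^jS,
\]
and let $Q_r=\sum_{\xi\in Z_r}P_\xi$ for $r=0,1,2$. These are complementary projections on the space of smooth $p$-forms, and they commute with $\Delta$. The group $L$ preserves each $Z_r$, while $A^t$ interchanges $Z_1$ and $Z_2$. By \eqref{Freq}, the $Q_r$ therefore commute with $\iota^*$ and with $E$, and
\begin{equation}\label{Swap}
\alpha_+^*Q_0=Q_0\alpha_+^*,\qquad \alpha_+^*Q_1=Q_2\alpha_+^*,\qquad \alpha_+^*Q_2=Q_1\alpha_+^* .
\end{equation}

From now on, restrict all these operators to the $E$-invariant $p$-forms. For such a form $\omega$, we have $Q_0\omega=\eta(s)+ds\wedge\zeta(s)$ with $\eta(s)\in\mathcal I^p$ and $\zeta(s)\in\mathcal I^{p-1}$. The map $\iota^*$ multiplies $\eta$ by $(-1)^p$ and $\zeta$ by $(-1)^{p-1}$. Whichever of the two has odd degree vanishes by hypothesis, so
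\begin{equation}\label{ZeroMode}
\iota^*Q_0=Q_0 .
\end{equation}

Define the transplantation operator by
\[
U=Q_0+Q_1+\iota^*Q_2 .
\]
It commutes with $\Delta$, and $U^2=I$. By \eqref{Swap} and \eqref{ZeroMode},
\[
\alpha_-^*U=\iota^*\alpha_+^*(Q_0+Q_1+\iota^*Q_2)=(\iota^*Q_0+\iota^*Q_2+Q_1)\,\alpha_+^*=U\alpha_+^* .
\]
Thus $\omega$ is $\alpha_+$-invariant if and only if $U\omega$ is $\alpha_-$-invariant. For every $\lambda$, the operator $U$ is therefore an isomorphism from the $\lambda$-eigenspace of $\Delta$ on the $p$-forms of $M_+$ onto that of $M_-$.
\end{proof}

\section{Construction}\label{Construction}

We can now prove the main result.

\begin{theorem}\label{Main}
For every $n\ge4$ there are two isospectral closed Riemannian $n$-manifolds, one orientable and the other nonorientable. They are locally homogeneous and have a common Riemannian double cover.
\end{theorem}

\begin{proof}
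We begin with $n=4$. Take $m=3$, let $E$ be trivial, and let
\begin{equation}\label{Matrix}
A=\begin{bmatrix}0&1&0\\0&0&1\\1&1&1\end{bmatrix}.
\end{equation}
Then $\det A=1$. The characteristic polynomial $t^3-t^2-t-1$ has discriminant $-44$ and is negative at $t=1$. So $A$ has one real eigenvalue $\mu>1$ and two nonreal eigenvalues $\beta,\bar\beta$, with $|\beta|^2=\mu^{-1}$. In particular, (a) holds.

Choose real-linear coordinates $(x,z)\in\R\times\C$ on $\R^3$ in which $A(x,z)=(\mu x,\beta z)$, and put
\begin{equation}\label{Metric}
g_s=\mu^{-2s}dx^2+\mu^{s}|dz|^2 .
\end{equation}
Condition (b) holds because $\mu|\beta|^2=1$. By Theorem~\ref{Criterion}, the closed $4$-manifolds $M_+$ and $M_-$ are isospectral, and we have seen that they have a common double cover. Their universal cover is homogeneous, since the translations in $(x,z)$ and the maps
\[
(s,x,z)\mapsto(s+c,\ \mu^cx,\ \mu^{-c/2}z),\qquad c\in\R,
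\]
generate a transitive group of isometries.

The manifold $X$ is connected and orientable, so $M_\pm$ is orientable if and only if $\alpha_\pm$ preserves the orientation of $X$. The Jacobian determinant of $\alpha_\pm$ is $\det(\pm A)=\pm1$. Hence $M_+$ is orientable and $M_-$ is not.

For $n>4$, take the Riemannian product of each with the same flat torus of dimension $n-4$. The eigenvalues of a product are the sums of eigenvalues of its factors, and a product is orientable exactly when both factors are.
\end{proof}

B\'erard and Webb deduced from their examples that a complex structure on a surface with boundary is inaudible. The same holds for closed manifolds.

\begin{theorem}\label{Complex}
For every even $n\ge4$, there is a closed Hermitian manifold of real dimension $n$ that is isospectral to a closed manifold admitting no almost complex structure.
\end{theorem}

\begin{proof}
On the universal cover of the four-dimensional $M_+$, put $w=x+i\mu^s/\log\mu$. The coordinates $(w,z)$ identify this cover with the product of the upper half-plane and $\C$. The deck group is generated by translations and by $(w,z)\mapsto(\mu w,\beta z)$, all of which are holomorphic. So $M_+$ is a complex surface; it is one of those discovered by Inoue \cite{In}. Its metric equals $\mu^{-2s}|dw|^2+\mu^s|dz|^2$, which is Hermitian. For $n>4$, use a flat complex torus as the additional factor. The other manifold of the pair has no almost complex structure, since such a structure would orient it.
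\end{proof}

We also obtain examples with boundary for which the choice between the two classical boundary conditions makes no difference.

\begin{theorem}\label{Boundary}
For every $n\ge5$ there are two compact Riemannian $n$-manifolds with nonempty smooth boundary, one orientable and the other not, that are both Dirichlet isospectral and Neumann isospectral.
\end{theorem}

\begin{proof}
Take $M_\pm\times B$, where $M_\pm$ is the four-dimensional pair and $B$ is the closed unit ball of $\R^{n-4}$. For either boundary condition, the eigenvalues are the sums of an eigenvalue of $M_\pm$ and an eigenvalue of $B$ for that condition.
\end{proof}

\begin{remarks}
The following comments concern the four-dimensional case.
\begin{enumerate}
\item The manifold $M_+$ is even parallelizable. Indeed, $\partial/\partial s$ and the vertical fields $(\mu^s,0)$, $(0,\beta^s)$, $(0,i\beta^s)$ form an $\alpha_+$-invariant frame, for any choice of $\log\beta$.
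\item There are infinitely many topologically distinct pairs. The proof of Theorem~\ref{Main} applies to the companion matrix $A_j$ of $t^3-jt^2-1$ for any $j\ge1$, since this polynomial has discriminant $-4j^3-27$ and value $-j$ at $t=1$. The torsion subgroup of $H_1(M_+;\Z)$ then has order $|\det(A_j-I)|=j$.
\item Local homogeneity plays no part in the isospectrality. Any family satisfying (b) may replace \eqref{Metric}, so $M_+$ and $M_-$ carry an infinite-dimensional family of isospectral pairs of metrics.
\end{enumerate}
\end{remarks}

\section{The eigenfunctions}\label{Eigen}

For the pair given by \eqref{Matrix} and \eqref{Metric}, the transplantation can be made explicit by separating variables as in \cite{BDV}. The volume element of $g_s$ does not depend on $s$, so, with $z=z_1+iz_2$,
\[
\Delta=-\partial_s^2-\mu^{2s}\partial_x^2-\mu^{-s}\big(\partial_{z_1}^2+\partial_{z_2}^2\big).
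\]
For $\xi\in\Z^3$, write $\xi\cdot y=a_\xi x+\operatorname{Re}(b_\xi z)$ with $a_\xi\in\R$ and $b_\xi\in\C$. On functions $u(s)e^{2\pi i\xi\cdot y}$, the Laplacian acts by
\[
H_\xi=-\frac{d^2}{ds^2}+4\pi^2\big(a_\xi^2\mu^{2s}+|b_\xi|^2\mu^{-s}\big).
\]
The characteristic polynomial of $A$ is irreducible over $\Q$. Hence, for $\xi\ne0$, the vectors $\xi$, $A^t\xi$, $(A^t)^2\xi$ span $\R^3$. So $\xi$ lies in no proper $A^t$-invariant subspace, and neither $a_\xi$ nor $b_\xi$ vanishes. The potential therefore tends to $+\infty$ at both ends of $\R$. Thus $H_\xi$ is essentially self-adjoint on $C_c^\infty(\R)\subset L^2(\R)$ and has discrete spectrum.

\begin{prop}
Let $S$ be as in \eqref{Partition}. The spectrum of each of $M_+$ and $M_-$ is the union, with multiplicities, of the numbers $4\pi^2j^2$ for $j\in\Z$ and the spectra of the operators $H_\xi$ for $\xi\in S$.
\end{prop}

\begin{proof}
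A function $\sum_\xi f_\xi(s)e^{2\pi i\xi\cdot y}$ is $\alpha_\pm$-invariant exactly when
\[
f_{\pm A^t\xi}(s)=f_\xi(s+1)\qquad\text{for all }\xi .
\]
For $\xi=0$, this says that $f_0$ has period $1$, which accounts for the eigenvalues $4\pi^2j^2$. For $\xi\ne0$, it says that the invariant functions with frequencies in the $(\pm A^t)$-orbit of $\xi$ are those of the form
\[
\Phi^\pm_\xi u=\sum_{j\in\Z}u(s+j)\exp\big(2\pi i\,(\pm A^t)^j\xi\cdot y\big).
\]
The frequencies in this sum are distinct, so $\int_0^1\!\int_T|\Phi_\xi^\pm u|^2\,dy\,ds=\int_\R|u|^2\,ds$. Moreover, $\Delta\Phi^\pm_\xi u=\Phi^\pm_\xi H_\xi u$ for $u\in C_c^\infty(\R)$. Hence the part of $\Delta$ belonging to this orbit is unitarily equivalent to $H_\xi$. Finally, $S=-S$, so \eqref{Partition} shows that $S$ is a set of representatives both for the nonzero orbits of $A^t$ and for those of $-A^t$.
\end{proof}

For $\xi\in S$, the operator $U$ sends $\Phi^+_\xi u$ to $\Phi^-_\xi u$. It reverses the frequency of every second term of the series.

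\section{Isospectrality on forms}\label{Forms}

One might hope to recover orientability by adding the spectra on $1$-forms, $2$-forms, and so on up to a fixed degree. No fixed degree suffices.

\begin{theorem}\label{FormsThm}
Let $k\ge0$ be even and let $n\ge3k+4$. There are two closed, locally homogeneous Riemannian $n$-manifolds with a common Riemannian double cover, one orientable and the other not, that are $p$-isospectral for all $p=0,1,\dots,k$.
\end{theorem}

\begin{proof}
We choose $E$ so that there are no invariant constant forms of small odd degree. Its action is a threefold copy of the familiar one that defines a Hantzsche--Wendt manifold; see \cite{MR99} for those manifolds.

Let $N=k+1$, which is odd. Let $T=(\R^3/\Z^3)^N$, with the factors indexed by $\Z/N\Z$. On each factor, use the matrix \eqref{Matrix} and the metrics \eqref{Metric}. Then (a) and (b) hold. The point $h=(\frac12,\frac12,\frac12)\in\R^3/\Z^3$ satisfies $2h=0$ and is fixed by the matrix \eqref{Matrix}. Let
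\[
V=\Big\{v\in(\Z/2\Z)^N:\ \sum_jv_j=0\Big\},
\]
and for $v\in V$ define $e_v:T\to T$ by
\[
e_v(y)_j=(-1)^{v_j}y_j+v_{j+1}h .
\]
The two properties of $h$ show that $e_ve_{v'}=e_{v+v'}$, and that $e_v$ commutes with the monodromy and with $y\mapsto-y$. Each $e_v$ preserves the metrics. A nonzero $v\in V$ is not constant, because $N$ is odd, so there is a $j$ with $v_j=0$ and $v_{j+1}=1$. Then $e_v$ translates the $j$th factor by $h$, and so has no fixed point. Thus $E=\{e_v:v\in V\}$ satisfies (c).

Consider a product of coordinate differentials that has degree $d_j$ in the $j$th factor. The map $e_v^*$ multiplies it by $(-1)^{\sum v_jd_j}$. It is therefore $E$-invariant if and only if all the $d_j$ have the same parity. If in addition its total degree is odd, then every $d_j$ is odd, and the total degree is at least $N$. Since these products form a basis of simultaneous eigenvectors, $\mathcal I^d=0$ for all odd $d\le k$. By Theorem~\ref{Criterion}, the manifolds $M_\pm$ are $p$-isospectral for $0\le p\le k$. Their dimension is $3N+1=3k+4$.

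Each $e_v$ reverses the orientation of an even number of factors, so $E$ preserves the orientation of $X$. The Jacobian determinant of $\alpha_\pm$ is $(\pm1)^{3N}=\pm1$. Hence $M_+$ is orientable and $M_-$ is not. Local homogeneity follows as in Theorem~\ref{Main}. For larger $n$, multiply by a flat torus, and recall that the $p$-spectrum of a product is determined by the spectra of its factors in degrees at most $p$.
\end{proof}

\section{A Galois argument in constant curvature}\label{Galois}

The surfaces with boundary in \cite{BW} can be taken to be flat or hyperbolic. We now show that closed examples cannot have constant curvature, whatever their dimension.

\begin{theorem}\label{Constant}
Two isospectral closed manifolds of constant sectional curvature are either both orientable or both nonorientable.
\end{theorem}

As noted in the introduction, the flat case is proved in \cite{MR03}. For hyperbolic surfaces, a stronger statement is proved in \cite{DR} by counting geodesics. Our argument for hyperbolic manifolds instead separates the two kinds of closed geodesics by a field automorphism.

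Write a closed hyperbolic $n$-manifold, $n\ge2$, as $\Gamma\backslash\mathbb H^n$. Here $\Gamma$ is a torsion-free cocompact lattice in the subgroup $O^+(n,1)$ of $O(n,1)$ that preserves the upper sheet of the hyperboloid. Oriented closed geodesics correspond to nontrivial conjugacy classes $[\gamma]$ in $\Gamma$. If the geodesic has length $\ell$ and $q=e^\ell$, then the characteristic polynomial of $\gamma$ is
\begin{equation}\label{CharPoly}
(t-q)(t-q^{-1})\,h_\gamma(t),\qquad h_\gamma(t)=\det(tI-m_\gamma),
\end{equation}
where $m_\gamma\in O(n-1)$ is the holonomy. The element $\gamma$ reverses orientation exactly when $\det\gamma=\det m_\gamma=-1$.

All these geodesics are nondegenerate and have Morse index zero. By the trace formula of Duistermaat and Guillemin \cite[Theorem~4.5]{DG}, the spectrum therefore determines, for each $\ell>0$, the finite sum
\[
\sum_{\ell(\gamma)=\ell}\frac{\ell}{\nu(\gamma)\,|\det(I-\mathcal P_\gamma)|^{1/2}}
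\]
over conjugacy classes. Here $\nu(\gamma)$ is the number of times the geodesic covers a primitive one, and $\mathcal P_\gamma$ is its linearized Poincar\'e map. The latter has the same eigenvalues as $qm_\gamma\oplus q^{-1}m_\gamma$, so $|\det(I-\mathcal P_\gamma)|=q^{1-n}h_\gamma(q)^2$. Also $h_\gamma(q)>0$, since $q>1$. Thus the spectrum determines
\begin{equation}\label{Weight}
W_\Gamma(\ell)=\sum_{\ell(\gamma)=\ell}\frac1{\nu(\gamma)\,h_\gamma(q)} .
\end{equation}

We need an orientation-reversing element for which $q$ and $q^{-1}$ are Galois conjugate. Prescribing the Galois action on eigenvalues by local conditions is an idea of Prasad and Rapinchuk \cite{PR}. The first half of the proof below is the usual strong approximation argument, as in \cite{No}. We include it because we work over a finitely generated field and in a prescribed coset. In the rest of this section, $p$ denotes a prime. We use the following three theorems.
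\begin{itemize}
\item (Cassels \cite{Ca}) Let $K$ be a finitely generated field of characteristic zero, and let $C\subset K^\times$ be finite. For infinitely many $p$, there is an embedding $K\to\Q_p$ that takes $C$ into $\Z_p^\times$.
\item (Jordan) A subgroup of $GL_d(\F_p)$ of order prime to $p$ has an abelian normal subgroup whose index is bounded in terms of $d$ alone. In particular, it satisfies an identity $[a^J,b^J]=1$, where $J\ge1$ depends only on $d$.
\item (Nori \cite[Theorem~B]{No}) For a subgroup $H\subset GL_N(\F_p)$, let $H^+$ be the subgroup generated by its elements of order $p$. Let $\mathbf H$ be the algebraic group generated by the one-parameter groups $t\mapsto\exp(t\log u)$, for $u\in H$ of order $p$. If $p$ is large enough in terms of $N$, then $H^+=\mathbf H(\F_p)^+$.
\end{itemize}

\begin{lemma}\label{Generic}
Suppose that $\Gamma$ contains an element of determinant $-1$, and that its matrix entries lie in a finitely generated field $K\subset\C$. Then there is a $\gamma\in\Gamma$ of determinant $-1$, each of whose eigenvalues is conjugate over $K$ to its inverse.
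\end{lemma}

\begin{proof}
Enlarging $K$ only strengthens the conclusion, so assume that $i\in K$. After conjugation by $\operatorname{diag}(1,\dots,1,i)$, the group $\Gamma$ lies in $O_N(K)$, where $O_N$ is the orthogonal group of the sum of $N=n+1\ge3$ squares. By the Borel density theorem \cite{Bo}, $\Gamma^0=\Gamma\cap SO_N$ is Zariski dense in $SO_N$.

\smallskip
\emph{Step 1: choice of a prime.} Write $\so_N=\bigoplus_j\fg_j$ as a sum of simple ideals. There is one summand unless $N=4$, when there are two, the self-dual and anti-self-dual parts. In all cases, fix bases of the summands over $\Z[1/2]$. Over $\C$, the $\fg_j$ are irreducible and inequivalent representations of $SO_N$. By Burnside's theorem and Zariski density, $\Ad(\Gamma^0)$ contains a basis of $\bigoplus_j\End(\fg_j)$. Let $c_0\in K^\times$ be the determinant of this basis relative to the elementary matrices.

Choose $J$ so that Jordan's identity holds in all the dimensions $\dim\fg_j$. The $J$th powers in $SO_N(\C)$ fill a neighborhood of the identity, and $\fg_j$ is simple. So the identity $\Ad[a^J,b^J]|_{\fg_j}=I$ fails on $SO_N(\C)$, and by density it fails for some $a_j,b_j\in\Gamma^0$. Let $c_j$ be a nonzero entry of $\Ad[a_j^J,b_j^J]|_{\fg_j}-I$.

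Apply Cassels' theorem to the set consisting of $c_0$, the $c_j$, and the nonzero entries of a finite symmetric generating set of $\Gamma$. Take $p$ large in terms of $N$. Then $\Gamma\subset O_N(\Z_p)$. Let $H\subset SO_N(\F_p)$ be the reduction of $\Gamma^0$.

\smallskip
\emph{Step 2: $H$ contains the kernel $\Omega$ of the spinor norm on $SO_N(\F_p)$.} Since $c_j$ is a unit, Jordan's theorem shows that the image of $H$ in $GL(\fg_j(\F_p))$ has order divisible by $p$. So some $u_j\in H$ of $p$-power order acts nontrivially on $\fg_j(\F_p)$. It is unipotent, and hence has order $p$, as $p>N$. Its logarithm has a nonzero component in $\fg_j$, since otherwise $u_j$ would centralize $\fg_j$.

The group $\mathbf H$ lies in $SO_N$, and its Lie algebra contains every $\log u_j$. This Lie algebra is stable under $\Ad(H)$. Since $c_0$ is a unit, it is therefore stable under $\bigoplus_j\End(\fg_j)$. It follows that it is all of $\so_N$, so $\mathbf H=SO_N$. By Nori's theorem, $H$ contains all unipotent elements of $SO_N(\F_p)$. These generate $\Omega$, because $N\ge3$ and $p\ge5$.

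\smallskip
\emph{Step 3: choice of $\gamma$.} Every nondegenerate quadratic space of dimension at least $3$ over $\F_p$ contains an anisotropic plane. Hence there is an orthogonal decomposition
\[
\F_p^N=V_1\oplus\dots\oplus V_r\oplus V',
\]
in which $r\ge1$, the $V_j$ are anisotropic planes, and $\dim V'$ is $1$ or $2$. Each group $SO(V_j)$ is cyclic of order $p+1$. Its elements have eigenvalues $x,x^{-1}\in\F_{p^2}$ with $x^p=x^{-1}$. The spinor norm takes both values on $SO(V_j)$, since $V_j$ represents every element of $\F_p^\times$.

Fix $\gamma_0\in\Gamma$ of determinant $-1$, with reduction $\bar\gamma_0$, and fix a reflection $\rho$ of $V'$. Consider
\[
g=\theta_1\oplus\dots\oplus\theta_r\oplus\rho,\qquad \theta_j\in SO(V_j).
\]
First choose $\theta_2,\dots,\theta_r$ so that their eigenvalues are all distinct and different from $\pm1$. Then $(p+1)/2$ choices of $\theta_1$ give $\bar\gamma_0^{-1}g\in\Omega$. Since $p$ is large, one of them also makes all the eigenvalues of $g$ distinct. By Step~2, $g$ is the reduction of some $\gamma\in\gamma_0\Gamma^0$, and $\det\gamma=-1$.

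By Hensel's lemma, the eigenvalues of $\gamma$ lie in the unramified quadratic extension of $\Q_p$, and they have distinct reductions. Let $x$ be one of them. Both $x^{-1}$ and the image of $x$ under Frobenius are eigenvalues of $\gamma$. They have the same reduction, so they are equal. Consequently, the roots of any factor in $K[t]$ of the characteristic polynomial of $\gamma$ form a set that is closed under inversion. Applied to the irreducible factors, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Constant}]
The dimension $n$, the volume and the total scalar curvature are audible. We may thus assume that $n\ge2$ and that the two manifolds have the same curvature, equal to $1$, $0$ or $-1$. Spherical space forms of odd dimension are orientable. In even dimension there are only the sphere and the real projective space, and their volumes differ. The flat case is the theorem of \cite{MR03} quoted above.

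Now let $\Gamma_1\backslash\mathbb H^n$ and $\Gamma_2\backslash\mathbb H^n$ be isospectral, and suppose that the first is nonorientable. Let $K\subset\R$ be the field generated by the matrix entries of both groups; it is finitely generated. Apply Lemma~\ref{Generic} to $\Gamma_1$ and $K$. Let $\ell$ be the length of the resulting element, and let $q=e^\ell$. There is then a $K$-automorphism $\sigma$ of $K(q)$ with $\sigma(q)=q^{-1}$.

Let $\gamma$ be any element of length $\ell$ in either group. By \eqref{CharPoly}, the coefficients of $h_\gamma$ lie in $K(q+q^{-1})$, so $\sigma$ fixes them. Since $m_\gamma^{-1}=m_\gamma^t$,
\[
\sigma\big(h_\gamma(q)\big)=h_\gamma(q^{-1})=\det(-q^{-1}m_\gamma)\det(qI-m_\gamma^{-1})=(-q)^{1-n}\det(\gamma)\,h_\gamma(q).
\]
Substituting in \eqref{Weight}, we find for $\Gamma=\Gamma_1$ and for $\Gamma=\Gamma_2$ that
\[
W_\Gamma(\ell)-(-q)^{1-n}\,\sigma\big(W_\Gamma(\ell)\big)=\sum_{\substack{\ell(\gamma)=\ell\\ \det\gamma=-1}}\frac{2}{\nu(\gamma)\,h_\gamma(q)} .
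\]
By isospectrality, the left side is the same for both groups. For $\Gamma_1$, the right side is a nonempty sum of positive terms. So the sum is nonempty for $\Gamma_2$ as well, and $\Gamma_2\backslash\mathbb H^n$ is nonorientable.
\end{proof}

\section{Closed geodesics; concluding remarks}\label{Concluding}

\begin{remarks}
We end by relating the examples to two earlier results.
\begin{enumerate}
\item Doyle and Rossetti \cite{DR} noticed that the trace formula for hyperbolic surfaces has formal solutions in which exponentially many orientation-reversing geodesics balance a different number of orientation-preserving ones. They excluded these by the prime geodesic theorem. A balance of this kind does occur in our four-dimensional pair. The closed geodesics of length $j$ with velocity $\partial/\partial s$ come from the fixed points of $(\pm A)^j$ on $T$. There are $|\det(I-(\pm A)^j)|$ such points, and for each of them the weight $|\det(I-\mathcal P)|^{-1/2}$ is the reciprocal of this number. For odd $j$, these geodesics preserve orientation in $M_+$ and reverse it in $M_-$.
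\item Richardson and Stanhope \cite{RS} used heat invariants to prove that \emph{local} orientability of an orbifold is audible. Theorem~\ref{Main} shows that their result has no global counterpart, even in the absence of singular points and boundary.
\end{enumerate}
\end{remarks}

Our construction needs an odd-dimensional fiber satisfying (a). Since $GL_1(\Z)=\{\pm1\}$, it gives nothing below dimension $4$. The following questions remain.
\begin{itemize}
\item Is orientability audible for closed manifolds of dimension $2$ or $3$? By Theorem~\ref{Constant}, a counterexample cannot consist of two manifolds of constant curvature.
\item For a given $n$, what is the least $k$ such that the spectra in degrees $0,\dots,k$ determine the orientability of a closed $n$-manifold? It is at most $n$, and for $n\ge4$ Theorem~\ref{FormsThm} shows that it exceeds $2\lfloor(n-4)/6\rfloor$.
\end{itemize}

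\end{document}
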